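\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\av}[1]{\langle #1 \rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Harmonic measure on non-Lipschitz graphs]{Moduli of continuity and the dimension of harmonic measure on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

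\begin{abstract}
We show that for $n\ge 4$ and every $\alpha\in(0,1)$ there is an $\alpha$-H\"older graph in $\R^n$ such that the harmonic measures of both of its sides vanish on all sets of Hausdorff dimension less than
\[
n-1+c(1-\alpha).
\]
Here $c>0$ depends only on $n$, and the order $1-\alpha$ is optimal. Thus the planar theorems of Makarov and of Jones and Wolff fail in these dimensions even for graph domains.

We also identify the exact threshold. Harmonic measure is carried by a set of $\sigma$-finite $\cH^{n-1}$ measure on every graph with a given modulus of continuity if and only if the modulus is Lipschitz.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix an integer $n\ge4$, and write the points of $\R^n$ as
\[
X=(x,x_n)\in\R^{n-1}\times\R .
\]
A bounded continuous function $f:\R^{n-1}\to\R$ splits the space into its graph $\Gamma_f$ and the two domains
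\[
\Omega_f^{\pm}:=\{X:\pm(x_n-f(x))>0\}.
\]
The \textit{harmonic measure} $\omega_f^\pm$ with pole $X_0\in\Omega_f^\pm$ is the measure on $\Gamma_f$ for which $\int g\,d\omega_f^\pm$ is the value at $X_0$ of the Perron solution in $\Omega_f^\pm$ with data $g\in C_c(\Gamma_f)$. Its null sets do not depend on the pole.

If $f$ is Lipschitz, then $\omega_f^\pm$ has the same null sets as $\cH^{n-1}|_{\Gamma_f}$, by Dahlberg's theorem \cite{Dah}. If $f$ is only H\"older continuous, the graph may have dimension larger than $n-1$. The question is then whether harmonic measure still selects an $(n-1)$-dimensional part of the graph, as it does in the plane. We answer this question in the negative, for every regularity class weaker than the Lipschitz class in the following sense.

\begin{definition}\label{def:modulus}
A \textit{modulus} is a continuous non-decreasing function $m:(0,\infty)\to(0,\infty)$ with $m(0+)=0$ such that
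\[
L(t):=m(t)/t
\]
is non-increasing. We write $f\in C_m$ if $f:\R^{n-1}\to\R$ is bounded and $|f(x)-f(y)|\le Cm(|x-y|)$ for some $C$ and all $x\ne y$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $n\ge4$. For a modulus $m$, these three conditions are equivalent.
\begin{itemize}
\item[(a)] $m(t)=O(t)$ as $t\to0$.
\item[(b)] For every $f\in C_m$, the measures $\omega_f^+$ and $\omega_f^-$ are carried by a set of $\sigma$-finite $\cH^{n-1}$ measure.
\item[(c)] For every $f\in C_m$, there is a Borel set $E$ with $\cH^{n-1}(E)<\infty$ and $\omega_f^+(E)+\omega_f^-(E)>0$.
\end{itemize}
\end{theorem}

The size of the sets that carry harmonic measure has been studied for a long time. Makarov \cite{Mak} proved that the harmonic measure of a simply connected planar domain has dimension one. Jones and Wolff \cite{JW} proved that the dimension is at most one for any planar domain, and Wolff \cite{Wol93} found a carrier of $\sigma$-finite length. In space, Bourgain \cite{Bou} showed that the dimension stays below the ambient dimension by a definite amount.

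Wolff \cite{Wol95} then disproved the direct analogue of the planar results by constructing a snowflake domain in $\R^3$ whose harmonic measure has dimension larger than two. His starting point was that a small bump on a plane can make the integral $\int|\nabla G|\log|\nabla G|$ over the boundary negative, where $G$ is the Green function with pole at infinity. Lewis, Verchota and Vogel \cite{LVV} extended the construction to higher dimensions and showed that the harmonic measures on both sides can have large dimension at once. Lewis, Nystr\"om and Vogel \cite{LNV} adapted it to $p$-harmonic measure. The papers \cite{Wol95,LVV} are the closest to ours. In these constructions each generation of bumps is erected along the normals of the previous one, and nothing keeps the normals in a hemisphere. To our knowledge, no graph with harmonic measure of dimension larger than $n-1$ has been exhibited before, even a merely continuous one.

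The substance of Theorem \ref{thm:main} is the implication from (c) to (a). It follows from a quantitative statement, in which $\cH^h$ is the Hausdorff measure with gauge $h$.

\begin{theorem}\label{thm:gauge}
Let $n\ge4$. There is $c=c(n)>0$ with the following property. If $m$ is a modulus for which $L$ is unbounded, and
\[
h(t):=t^{n-1}L(t)^{-c},
\]
then there is $f\in C_m$ such that, for both signs,
\begin{equation}\label{eq:density}
\lim_{t\to0}\frac{\omega_f^\pm(B(X,t))}{h(t)}=0\quad\text{for $\omega_f^\pm$-almost every } X .
\end{equation}
In particular, $\omega_f^+(E)=\omega_f^-(E)=0$ for every Borel set $E$ with $\cH^h(E)<\infty$.
\end{theorem}

The choice $m(t)=t^\alpha$ gives the result on H\"older graphs.

\begin{corollary}\label{cor:holder}
Let $n\ge4$ and $0<\alpha<1$. There is a bounded $\alpha$-H\"older function $f$ such that $\omega_f^+$ and $\omega_f^-$ vanish on every Borel set of Hausdorff dimension less than $n-1+c(1-\alpha)$.
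\end{corollary}

Only the value of $c$ can be improved in these two statements. Indeed, if $f\in C_m$ and $t\le1$, the graph over a unit cube is covered by $Ct^{1-n}L(t)$ balls of radius $t$. So Theorem \ref{thm:gauge} is false for $c=1$, and an $\alpha$-H\"older graph has dimension at most $n-1+(1-\alpha)$. Our graphs can also be taken Reifenberg flat with arbitrarily small constant, at the expense of $c$; see Remark \ref{rem:flat}. We do not determine the best $c$, and we prove nothing about graphs in $\R^3$.

The function $f$ is a sum of corrugations on widely separated scales, somewhat in the manner of Nash \cite{Nas}. Wolff's effect requires a profile that oscillates in two independent directions. We take both directions horizontal and orthogonal to the gradient of the function built so far, which is possible because $n-1\ge3$. These directions are tangent to the current graph however steep it has become. Adding a suitable multiple of the profile to the function then has the same local effect as erecting the profile along the normal, and the surface remains a graph.

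The entropy integral and its third order expansion are due to Wolff; we prove the periodic version that we need. The iteration is done differently. Explicit barriers bound the Green function by a product with one factor per scale, and we show that a moment of this product decays. The two sides are handled together by choosing the sign of each corrugation in favor of the side with the larger product.

Section \ref{sec:prelim} contains the periodic model and reduces the theorems to a statement about a prescribed sequence of scales. We build the graph in Section \ref{sec:graph}, estimate the Green function in Section \ref{sec:barrier}, and prove the moment bound and conclude in Section \ref{sec:moment}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Balls $B(X,t)$ are closed, and $Y=(y,y_n)$. The norm of a Hessian is its operator norm. Signs $\sigma,\tau\in\{+,-\}$ are identified with $\pm1$. We write $\av{\cdot}$ for the mean over $\T^2=\R^2/(2\pi\Z)^2$. For a non-decreasing gauge $h$,
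\[
\cH^h(E)=\lim_{\eta\to0}\ \inf\Big\{\sum_i h(\diam E_i): E\subset\bigcup_iE_i,\ \diam E_i\le\eta\Big\}.
\]

\subsection{The Green function}\label{sec:green}
All our functions will satisfy $|f|\le1/10$. We place the pole of $\omega^\tau=\omega_f^\tau$ at $(0,10\tau)$ and let $G^\tau$ be the Green function of $\Omega_f^\tau$ with this pole, extended by zero. Comparison with the fundamental solution gives $0\le G^\tau\le1$ in the slab $\{|x_n|<2\}$. We use the standard identity $\int\psi\,d\omega^\tau=\int G^\tau\Delta\psi\,dY$, for $\psi\in C_c^\infty(\R^n)$ vanishing near the pole. Applied to a cutoff function, it gives
\begin{equation}\label{eq:riesz}
\omega^\tau(B(X,t))\le Ct^{n-2}\sup_{B(X,2t)}G^\tau,\qquad X\in\Gamma_f,\quad 0<t\le\tfrac12 .
\end{equation}

\begin{definition}
A function $u$ is \textit{admissible} for $\Omega_f^\tau$ if it is non-negative, continuous and subharmonic in $\{|x_n|<2\}$ and vanishes outside $\Omega_f^\tau$.
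\end{definition}

Exhausting $\Omega_f^\tau$ by smooth bounded domains shows that, in the slab, $G^\tau$ is an increasing limit of admissible functions. Hence no regularity of the boundary is needed when we bound $G^\tau$ from above.

\subsection{A periodic model}
Points of the model space $\R^2\times\R$ are written $(w,z)$.

\begin{lemma}\label{lem:model}
Let $0<\delta\le1/100$. There are $\varphi\in C^\infty(\T^2)$ with $|\varphi|+|\nabla\varphi|+|D^2\varphi|\le\delta$, an exponent $q>1$, and functions $U_+,U_-$ with the following properties.
\begin{itemize}
\item[(i)] $U_\sigma$ is smooth on $\{z\ge\sigma\varphi(w)\}$, periodic in $w$, harmonic in the interior and zero on the boundary. Moreover,
\[
|U_\sigma-z|\le\delta,\qquad|\nabla U_\sigma-(0,0,1)|\le\tfrac1{10},\qquad|D^2U_\sigma|\le1 .
\]
\item[(ii)] With $g_\sigma(w):=|\nabla U_\sigma(w,\sigma\varphi(w))|$ and $s:=(1+|\nabla\varphi|^2)^{1/2}$,
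\[
\av{g_+^q\,s}<1\qquad\text{and}\qquad\av{(g_+g_-)^{q/2}s}<1 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\xi_1=(1,0)$, $\xi_2=(0,1)$, $\xi_3=(-1,-1)$, and put
\[
\vartheta_i=\xi_i\cdot w,\qquad p(w)=\cos\vartheta_1+\cos\vartheta_2+\cos\vartheta_3 .
\]
For small real $\varepsilon$, let $v$ be the bounded harmonic function in $\{z>\varepsilon p(w)\}$ with boundary values $\varepsilon p$. It is periodic by uniqueness, and $|v|\le\max|\varepsilon p|$. Set $U=z-v$.

Let $\Lambda=(-\Delta_w)^{1/2}$. The function
\[
\tilde v=\varepsilon e^{-z\Lambda}p+\varepsilon^2e^{-z\Lambda}(p\Lambda p)
\]
is a finite combination of the harmonic functions $e^{i\xi\cdot w-|\xi|z}$. Its trace on $z=\varepsilon p$ equals $\varepsilon p+O(\varepsilon^3)$ in $C^3(\T^2)$. The maximum principle and the Schauder estimates \cite[Chapter 6]{GT} therefore give $v-\tilde v=O(\varepsilon^3)$ in $C^2$, uniformly up to the boundary. In particular the bounds in (i) hold for $U$ when $\varepsilon$ is small.

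Let $g=|\nabla U|$ on the boundary and $s=(1+\varepsilon^2|\nabla p|^2)^{1/2}$. The flux density
\[
N:=gs=(\partial_zU-\varepsilon\nabla p\cdot\nabla_wU)\big|_{z=\varepsilon p}
\]
has $\av N=1$, by the divergence theorem and the fact that $\nabla v\to0$ as $z\to\infty$. Differentiating $\tilde v$ gives
\[
N=1+\varepsilon N_1+\varepsilon^2N_2+O(\varepsilon^3),\qquad N_1=\Lambda p,\qquad N_2=\Lambda(p\Lambda p)+\operatorname{div}(p\nabla p).
\]
Now use $\av{N-1}=0$ and
\[
N\log N=(N-1)+\tfrac12(N-1)^2-\tfrac16(N-1)^3+O(\varepsilon^4),\qquad\log s=\tfrac12\varepsilon^2|\nabla p|^2+O(\varepsilon^4).
\]
The terms of order $\varepsilon^2$ in $\av{N\log N}-\av{N\log s}$ cancel, because $\av{N_1^2}=\av{|\nabla p|^2}$. Hence
\begin{equation}\label{eq:entropy}
\av{gs\log g}=\varepsilon^3\av{N_1N_2-\tfrac16N_1^3-\tfrac12N_1|\nabla p|^2}+O(\varepsilon^4).
\end{equation}

To evaluate the coefficient, let $a_i=|\xi_i|$, $S=\sum_{i\ne j}a_i^2a_j$ and $S'=\sum_ia_i^3$. If $i,j,l$ are distinct, then
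\[
\av{\cos\vartheta_i\cos\vartheta_j\cos\vartheta_l}=\tfrac14,\quad\av{\cos\vartheta_i\sin\vartheta_j\sin\vartheta_l}=-\tfrac14,\quad 2\xi_j\cdot\xi_l=a_i^2-a_j^2-a_l^2 .
\]
If two indices coincide, both means vanish. It follows that
\begin{gather*}
\av{N_1^3}=\tfrac32a_1a_2a_3,\qquad\av{N_1|\nabla p|^2}=\tfrac14(S-S'),\\
\av{N_1N_2}=\av{p\,\Lambda p\,\Lambda^2p}-\av{p\,\nabla\Lambda p\cdot\nabla p}=\tfrac14S-\tfrac14S'.
\end{gather*}
So the coefficient of $\varepsilon^3$ in \eqref{eq:entropy} is
\[
\frac{S-S'-2a_1a_2a_3}{8}=\frac{(a_1+a_2-a_3)(a_2+a_3-a_1)(a_3+a_1-a_2)}{8}=\frac{2-\sqrt2}{4}>0 .
\]

Fix a small $\varepsilon<0$, let $\varphi=\varepsilon p$, and let $U_\pm$ be the solutions for the parameters $\pm\varepsilon$. The function $q\mapsto\av{g_+^qs}$ equals $1$ at $q=1$, and its derivative there is negative by \eqref{eq:entropy}. The densities $g_+s$ and $g_-s$ have mean one and differ at first order in $\varepsilon$. Thus $\av{(g_+g_-)^{1/2}s}<1$, by the strict Cauchy--Schwarz inequality. Both inequalities in (ii) now hold for $q>1$ close to $1$.
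\end{proof}

We fix $\delta$, $\varphi$ and $q$ from now on; the value $\delta=1/100$ suffices for the theorems. The letter $C$ and the symbol $O(\cdot)$ refer to constants that depend only on $n$ and on these choices.

\subsection{Reduction to a sequence of scales}
The modulus enters the proof only through the choice of scales. We will prove the following statement.

\begin{theorem}\label{thm:scales}
Let $n\ge4$. There are $\rho\in(0,1/2)$ and $\theta\in(0,1)$ with the following property. Let $r_0=1$ and $0<r_{k+1}\le\rho r_k$ for $k\ge0$. Then there are a continuous $f$ with $|f|\le1/10$ and a constant $K$ such that
\begin{itemize}
\item[(i)] $|f(x)-f(y)|\le2^{k+1}|x-y|$ whenever $k\ge0$ and $|x-y|\ge r_{k+1}$;
\item[(ii)] for each sign $\tau$, for $\omega_f^\tau$-almost every $X$, and for all large $k$ depending on $X$,
\[
\omega_f^\tau(B(X,t))\le K\theta^kt^{n-1},\qquad r_{k+2}\le t\le r_{k+1}.
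\]
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:gauge} and \ref{thm:main}, assuming Theorem \ref{thm:scales}]
Let $L$ be unbounded and normalize $L(1)=1$. Define $r_{k+1}$ as the largest $t\le\rho r_k$ with $L(t)\ge2^{k+1}$. If $r_{k+1}=\rho r_k$, then $L(r_{k+1})\le L(r_k)/\rho$, since $m$ is non-decreasing. Otherwise $L(r_{k+1})=2^{k+1}$. By induction,
\[
2^k\le L(r_k)\le\rho^{-k}.
\]
Let $f$ be given by Theorem \ref{thm:scales}. If $r_{k+1}\le|x-y|\le r_k$, then (i) gives $|f(x)-f(y)|\le2m(|x-y|)$. The same bound is trivial for $|x-y|\ge1$, so $f\in C_m$.

Define $c>0$ by $\rho^c=\theta^{1/2}$. For $t\ge r_{k+2}$ we have $\theta^kL(t)^c\le\theta^{k/2-1}$. Hence (ii) implies \eqref{eq:density}.

Next let $\cH^h(E)<\infty$ and $\eta>0$. Let $E_j$ be the set of $X\in E$ such that $\omega^\tau(B(X,t))\le\eta h(t)$ for all $t\le1/j$. Covering $E_j$ by sets of diameter at most $1/j$ shows that its outer $\omega^\tau$ measure is at most $\eta\cH^h(E)$. By \eqref{eq:density}, the sets $E_j$ increase to $E$ up to a null set. Letting $j\to\infty$ and then $\eta\to0$ gives $\omega^\tau(E)=0$. This proves Theorem \ref{thm:gauge}.

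In Theorem \ref{thm:main}, (a) implies (b) because a Lipschitz graph has $\sigma$-finite $\cH^{n-1}$ measure, and (b) clearly implies (c). If (a) fails, then $L$ is unbounded and $h(t)\le t^{n-1}$ for small $t$. So the function in Theorem \ref{thm:gauge} violates (c).
\end{proof}

\section{Corrugations produce a graph}\label{sec:graph}

Let $M$ be a large number and put $\rho=M^{-10}$. We will impose finitely many lower bounds on $M$, depending only on $n$ and the periodic model. The constants $C$ do not depend on $M$. Fix a sequence $(r_k)$ as in Theorem \ref{thm:scales}.

\subsection{The construction}
Start from $f_0=0$. Given a smooth function $f_k$, write
\[
F_k(Y)=y_n-f_k(y),\qquad\lambda_k=|\nabla F_k|=(1+|\nabla f_k|^2)^{1/2},\qquad r=r_{k+1}.
\]
Let $\cQ_k$ be a tiling of $\R^{n-1}$ by a grid of closed cubes of side $M^2r$. For $Q\in\cQ_k$ with center $x_Q$, put $\lambda_Q=\lambda_k(x_Q)$. Since $n-1\ge3$, there are orthonormal vectors $e_Q^1,e_Q^2\in\R^{n-1}$ with
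\begin{equation}\label{eq:orth}
e_Q^1\cdot\nabla f_k(x_Q)=e_Q^2\cdot\nabla f_k(x_Q)=0 .
\end{equation}
This is the only place where we need $n\ge4$ rather than $n\ge 3$. Set
\[
w_Q(y)=r^{-1}(e_Q^1\cdot y,\ e_Q^2\cdot y).
\]
Let $\chi_Q$ be smooth and supported in the interior of $Q$, with $0\le\chi_Q\le1$ and with $\chi_Q=1$ at the points of $Q$ whose distance from $\partial Q$ is at least $Mr$. For large $M$ we may assume $|\nabla\chi_Q|\le r^{-1}$ and $|D^2\chi_Q|\le r^{-2}$. Given signs $\sigma_Q$, define
\begin{equation}\label{eq:step}
f_{k+1}=f_k+\sum_{Q\in\cQ_k}\sigma_Q\,\lambda_Q\,r\,\chi_Q\,\varphi(w_Q).
\end{equation}
The signs will be chosen in Section \ref{sec:moment}. Until then they are arbitrary, and no constant depends on them.

\subsection{Geometric estimates}
The slopes $\lambda_k$ may grow exponentially, so all bounds are stated relative to them.

\begin{lemma}\label{lem:geometry}
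The functions $f_k$ converge uniformly to a function $f$, and the following hold for all $k\ge0$.
\begin{itemize}
\item[(i)] $|D^2f_k|\le4\delta\lambda_k/r_k$, and $\log\lambda_k$ is Lipschitz with constant $4\delta/r_k$.
\item[(ii)] On $Q\in\cQ_k$ we have $|\nabla f_k-\nabla f_k(x_Q)|\le CM^{-8}\lambda_Q$ and $|\lambda_{k+1}-\lambda_Q|\le\lambda_Q/50$. In particular $\frac12\lambda_k\le\lambda_{k+1}\le2\lambda_k$.
\item[(iii)] $|f_{k+1}-f_k|\le2\delta\lambda_kr_{k+1}$ and $|f-f_k|\le4\delta\lambda_kr_{k+1}$.
\item[(iv)] If $x\in Q\in\cQ_k$ and $\dist(x,\partial Q)\ge2Mr_{k+1}$, then
\[
\lambda_{k+1}(x)=(1+O(M^{-8}))\,\lambda_Q\,s(w_Q(x)).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The Hessian bound in (i) is trivial for $k=0$. Assume it for some $k$. Since $|\nabla\lambda_k|\le|D^2f_k|$, the rest of (i) follows. As $\diam Q\le CM^{-8}r_k$, we also get the first bound in (ii). On $Q$, the increment $d_k=f_{k+1}-f_k$ satisfies
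\[
|d_k|\le\delta\lambda_Qr,\qquad|\nabla d_k|\le\delta\lambda_Q,\qquad|D^2d_k|\le2\delta\lambda_Q/r .
\]
This gives the rest of (ii) and the first bound in (iii). It also gives
\[
|D^2f_{k+1}|\le\frac{4\delta M^{-10}\lambda_k+2\delta\lambda_Q}{r}\le\frac{4\delta\lambda_{k+1}}{r_{k+1}},
\]
which closes the induction.

For $j\ge k$ we have $\lambda_jr_{j+1}\le(2\rho)^{j-k}\lambda_kr_{k+1}$. Summing over $j$ proves uniform convergence and the second bound in (iii).

At a point $x$ as in (iv), the vector $\nabla d_k(x)$ has length $\lambda_Q|\nabla\varphi(w_Q(x))|$. By \eqref{eq:orth} it is orthogonal to $\nabla f_k(x_Q)$. Thus
\[
1+|\nabla f_k(x_Q)+\nabla d_k(x)|^2=\lambda_Q^2\,s(w_Q(x))^2,
\]
and (iv) follows from (ii).
\end{proof}

\begin{proof}[Proof of part (i) of Theorem \ref{thm:scales}]
Lemma \ref{lem:geometry} gives $\lambda_k\le2^k$ and $|f|\le4\delta r_1\le1/10$. If $|x-y|\ge r_{k+1}$, then
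\[
|f(x)-f(y)|\le2^k|x-y|+8\delta\,2^kr_{k+1}\le2^{k+1}|x-y|.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:flat}
Let $X\in\Gamma_f$ and $r_{k+1}\le t\le r_k$, and put $\nu=\nabla F_k(X)/\lambda_k(x)$. Parts (i) and (iii) of Lemma \ref{lem:geometry} and Taylor's formula give
\[
\Big|\frac{y_n-f(y)}{\lambda_k(x)}-\nu\cdot(Y-X)\Big|\le16\delta t,\qquad Y\in B(X,t).
\]
The same holds for $t\ge1$ with $k=0$. So the two parts of $B(X,t)$ where $\pm\nu\cdot(Y-X)>16\delta t$ lie in $\Omega_f^\pm$. Both domains are therefore Reifenberg flat, with constant at most a fixed multiple of $\delta$.
\end{remark}

\section{Barriers imply Green function bounds}\label{sec:barrier}

Fix a sign $\tau$ and a point $x\in\R^{n-1}$. Write $\Omega=\Omega_f^\tau$ and $X=(x,f(x))$, and set
\[
\ell_k(Y)=\frac{\tau F_k(Y)}{\lambda_k(x)},\qquad T_k=\{Y\in\Omega:|y-x|\le Mr_{k+1},\ \ell_k(Y)\le Mr_{k+1}\}.
\]
The function $\ell_k$ plays the role of the signed distance to the graph of $f_k$. The region $T_k$ may be much taller than it is wide, but it lies in $\{|y_n|\le1\}$ because $\lambda_k\le2^k$. Lemma \ref{lem:geometry} gives
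\begin{align}
\ell_k(Y)&\ge-\tfrac1{10}r_{k+1}&&\text{if }Y\in\overline\Omega,\ |y-x|\le r_k,\label{eq:lower}\\
\ell_k(Y)&\le2\max(\ell_{k+1}(Y),0)+\tfrac1{10}r_{k+1}&&\text{if }|y-x|\le r_k.\label{eq:nested}
\end{align}

\subsection{Passing from one scale to the next}
Near the faces of the cubes we lose a fixed constant. Away from them we recover the factor of the periodic model, up to an error $O(1/M)$. Neither estimate depends on how small $r_{k+2}/r_{k+1}$ is.

\begin{lemma}\label{lem:barrier}
There is $C_0\ge2$, independent of $M$, with the following property. Let $u$ be admissible for $\Omega$ and suppose that
\begin{equation}\label{eq:hyp}
u\le\ell_k+2r_{k+1}\quad\text{on }T_k .
\end{equation}
Then
\begin{itemize}
\item[(i)] $u\le C_0(\ell_{k+1}+2r_{k+2})$ on $T_{k+1}$;
\item[(ii)] $u\le C_0t$ on $B(X,2t)$ whenever $r_{k+2}\le t\le r_{k+1}$;
\item[(iii)] if $x\in Q\in\cQ_k$ and $\dist(x,\partial Q)\ge2Mr_{k+1}$, then
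\[
u\le(1+C_0/M)\,g_{\tau\sigma_Q}(w_Q(x))\,(\ell_{k+1}+2r_{k+2})\quad\text{on }T_{k+1}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $r=r_{k+1}$ and $r'=r_{k+2}$, so that $r'\le M^{-10}r$.

\textit{Step 1: A barrier at an arbitrary point.}
Let $\kappa=1/(4n)$, $V=\ell_{k+1}+r'$ and
\[
\cC=\{Y\in\Omega:|y-x|<\kappa r,\ V(Y)<\kappa r\}.
\]
This is a bounded open set. On its closure $V\ge0$ by \eqref{eq:lower}, while $|\nabla V|\ge9/10$ and $|\Delta V|\le n/r$ by Lemma \ref{lem:geometry}(i). There we also have $\ell_k\le r$ by \eqref{eq:nested}, so $u\le3r$ by \eqref{eq:hyp}. The function
\[
P=|y-x|^2+2nV(2\kappa r-V)
\]
is non-negative on $\overline\cC$, and $P\ge\kappa^2r^2$ on $\partial\cC\cap\Omega$. Moreover
\[
\Delta P=2(n-1)+4n(\kappa r-V)\Delta V-4n|\nabla V|^2\le2n+4n^2\kappa-3n=0 .
\]
Since $u=0$ on $\partial\Omega$, the maximum principle gives
\begin{equation}\label{eq:crude}
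u\le\frac{3P}{\kappa^2r}\le C\Big(V+\frac{|y-x|^2}{r}\Big)\quad\text{in }\cC .
\end{equation}

We have $T_{k+1}\subset\cC$. On $T_{k+1}$ it also holds that $|y-x|^2/r\le r'$, and (i) follows.

If $r'\le t\le\kappa r/10$, then $V\le6t$ on $B(X,2t)$ by Lemma \ref{lem:geometry}. Hence $B(X,2t)\cap\Omega\subset\cC$, and \eqref{eq:crude} gives $u\le Ct$ on $B(X,2t)$. If $\kappa r/10\le t\le r$, then $\ell_k\le5r$ on $B(X,2t)$, and \eqref{eq:hyp} gives $u\le7r\le Ct$ there. This proves (ii).

\textit{Step 2: Transplanting the model solution.}
Let $x$ and $Q$ be as in (iii), and put $\sigma=\tau\sigma_Q$. We now let
\[
\cC=\{Y\in\Omega:|y-x|<Mr,\ \ell_k(Y)<Mr\}.
\]
For $Y\in\overline\cC$ we have $y\in Q$ and $\chi_Q(y)=1$. Define
\[
w=w_Q(y),\qquad z=\frac1r\Big(\frac{\tau F_k(Y)}{\lambda_Q}+r'\Big).
\]
By \eqref{eq:step},
\begin{equation}\label{eq:height}
z-\sigma\varphi(w)=\frac1r\Big(\frac{\tau F_{k+1}(Y)}{\lambda_Q}+r'\Big).
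\end{equation}
This is positive on $\overline\cC$, since $\tau F_{k+1}\ge-|f-f_{k+1}|\ge-\lambda_Qr'/10$ there. So we may now set
\[
V(Y)=r\,U_\sigma(w,z)\ge0 .
\]
From $|U_\sigma-z|\le\delta$ and $\lambda_k(x)/\lambda_Q=1+O(M^{-8})$ we get
\begin{equation}\label{eq:Vl}
|V-\ell_k|\le r\quad\text{on }\overline\cC .
\end{equation}
The gradients of the three components of $Y\mapsto r(w,z)$ are $(e_Q^1,0)$, $(e_Q^2,0)$ and $\tau\nabla F_k/\lambda_Q$. By \eqref{eq:orth} they are orthonormal at $y=x_Q$. By Lemma \ref{lem:geometry}(ii), their Gram matrix is $I+O(M^{-8})$ for all $y\in Q$. In addition $|D^2F_k|/\lambda_Q\le M^{-10}/r$. As $U_\sigma$ is harmonic, the chain rule and Lemma \ref{lem:model}(i) give
\begin{equation}\label{eq:almost}
|\Delta V|\le CM^{-8}/r,\qquad|\nabla V|\ge\tfrac45 .
\end{equation}

\textit{Step 3: The sharp barrier.}
Put
\[
P=|y-x|^2+2nV(4Mr-V),\qquad W=V+\frac{3P}{M^2r}.
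\]
By \eqref{eq:Vl} we have $0\le V\le2Mr$, so $P\ge0$ on $\overline\cC$. By \eqref{eq:almost},
\[
\Delta P\le2(n-1)+CM^{-7}-\tfrac{64}{25}n\le-2,\qquad\Delta W\le\frac{CM^{-8}-6M^{-2}}{r}<0 .
\]
At a point of $\partial\cC\cap\Omega$, either $|y-x|=Mr$ or $V\ge(M-1)r$. In both cases $P\ge M^2r^2$. Thus \eqref{eq:hyp} and \eqref{eq:Vl} give $u\le V+3r\le W$ at such points. On $\partial\cC\cap\partial\Omega$ we have $u=0\le W$. By the maximum principle,
\begin{equation}\label{eq:sharp}
u\le W\le\Big(1+\frac{24n}{M}\Big)V+\frac{3|y-x|^2}{M^2r}\quad\text{in }\cC .
\end{equation}

Let $Y\in T_{k+1}$. Then $Y\in\cC$ by \eqref{eq:nested}. Write $w_0=w_Q(x)$, $g=g_\sigma(w_0)$ and $s=s(w_0)$. Both $|w-w_0|$ and the height \eqref{eq:height} are $O(M^{-9})$. At the boundary point $(w_0,\sigma\varphi(w_0))$ we have $\partial_zU_\sigma=g/s\ge9/10$. Integrating $\partial_zU_\sigma$ upward from $(w,\sigma\varphi(w))$ and using $|D^2U_\sigma|\le1$, we find
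\[
V(Y)\le(1+CM^{-9})\,g\,\Big(\frac{\tau F_{k+1}(Y)}{s\lambda_Q}+\frac{r'}{s}\Big)\le(1+CM^{-9})\,g\,\Big(\ell_{k+1}(Y)+\frac32r'\Big).
\]
The second inequality uses Lemma \ref{lem:geometry}(iv) and $|\ell_{k+1}(Y)|\le Mr'$. The last term in \eqref{eq:sharp} is at most $3(r')^2/r\le gr'/2$. This proves (iii).
\end{proof}

\subsection{The product bound}
For $x\in Q\in\cQ_k$, let
\[
\psi_Q(x)=\min\Big(1,\ \max\Big(0,\ \frac{\dist(x,\partial Q)}{Mr_{k+1}}-2\Big)\Big)
\]
and
\[
J_k^\tau(x)=\Big(1+\frac{C_0}{M}\Big)\Big(\psi_Q(x)\,g_{\tau\sigma_Q}(w_Q(x))+(1-\psi_Q(x))\,C_0\Big).
\]
Define the weights
\[
b_0^\tau=1,\qquad b_{k+1}^\tau=J_k^\tau\,b_k^\tau .
\]
The function $J_k^\tau$ takes one constant value near all faces of the cubes. It lies between $9/10$ and $C$, and it is Lipschitz with constant $C/r_{k+1}$. Summing a geometric series, we get
\begin{equation}\label{eq:loglip}
|\log b_k^\tau(x)-\log b_k^\tau(y)|\le C|x-y|/r_k .
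\end{equation}

\begin{corollary}\label{cor:ball}
For $X=(x,f(x))$, $k\ge0$ and $r_{k+2}\le t\le r_{k+1}$,
\[
\omega^\tau(B(X,t))\le Cr_1^{-1}\,b_k^\tau(x)\,t^{n-1}.
\]
\end{corollary}

\begin{proof}
Let $u\le1$ be admissible. We claim that
\[
u\le r_1^{-1}b_k^\tau(x)(\ell_k+2r_{k+1})\quad\text{on }T_k
\]
for all $k$. For $k=0$ this follows from \eqref{eq:lower}. To pass from $k$ to $k+1$, apply Lemma \ref{lem:barrier} to $r_1u/b_k^\tau(x)$. Where $\psi_Q(x)=0$, use part (i). Elsewhere use part (iii), noting that $g_\pm\le C_0$. This proves the claim.

Part (ii) of the lemma now gives $u\le C_0r_1^{-1}b_k^\tau(x)t$ on $B(X,2t)$. By Subsection \ref{sec:green} the same bound holds for $G^\tau$, and \eqref{eq:riesz} completes the proof.
\end{proof}

\section{Moment decay implies vanishing density}\label{sec:moment}

\subsection{The choice of signs}
The weights $b_k^\pm$ depend only on the choices made for $\cQ_0,\dots,\cQ_{k-1}$. We may therefore choose the signs recursively so that
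\begin{equation}\label{eq:sign}
b_k^{\sigma_Q}(x_Q)\ge b_k^{-\sigma_Q}(x_Q),\qquad Q\in\cQ_k .
\end{equation}
The larger weight then receives the favorable factor $g_+$. The mixed term in the next lemma pays for the unfavorable factor received by the smaller weight.

\begin{lemma}\label{lem:psi}
There are $A>0$ and $\gamma_0\in(0,1)$ such that the function
\[
\Psi(a,b)=a^q+b^q+A(ab)^{q/2}
\]
satisfies $\av{\Psi(ag_+,bg_-)\,s}\le\gamma_0\Psi(a,b)$ whenever $a\ge b>0$.
\end{lemma}

\begin{proof}
Let $I_\pm=\av{g_\pm^qs}$ and $I_0=\av{(g_+g_-)^{q/2}s}$. Since $b^q\le(ab)^{q/2}$, the mean in question is at most
\[
I_+a^q+(I_0+I_-/A)\,A(ab)^{q/2}.
\]
By Lemma \ref{lem:model}(ii), $\gamma_0=\max(I_+,I_0+I_-/A)$ is less than one for large $A$.
\end{proof}

\subsection{The moment estimate}
Put $\gamma=(1+\gamma_0)/2$. In the next lemma, $\lambda_k\,dx$ is the surface measure on the graph of $f_k$.

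\begin{lemma}\label{lem:moment}
If $M$ is large enough, then for all $R\ge1$, all $k\ge0$ and both signs $\tau$,
\[
\int_{|x|\le R}(b_k^\tau)^q\,\lambda_k\,dx\le CR^{n-1}\gamma^k .
\]
\end{lemma}

\begin{proof}
Let $E_k=\Psi(b_k^+,b_k^-)\lambda_k$. Fix $Q\in\cQ_k$, and let $a\ge b$ be the two numbers in \eqref{eq:sign}. By \eqref{eq:loglip} and Lemma \ref{lem:geometry}, each of the functions $b_k^\pm$, $\lambda_k$ and $E_k$ is equal on $Q$ to its value at $x_Q$, up to a factor $1+O(M^{-8})$.

Let $Q^\circ=\{x\in Q:\psi_Q(x)=1\}$. The function $\Psi$ is symmetric, increasing in each variable and homogeneous of degree $q$. So the definition of $J_k^\pm$ and Lemma \ref{lem:geometry}(iv) give
\[
E_{k+1}\le(1+C/M)\,\lambda_Q\,H(w_Q)\quad\text{on }Q^\circ,\qquad H:=\Psi(ag_+,bg_-)\,s .
\]
On $Q\setminus Q^\circ$ we have $E_{k+1}\le CE_k(x_Q)$, and $|Q\setminus Q^\circ|\le C|Q|/M$.

Extend $e_Q^1,e_Q^2$ to an orthonormal basis of $\R^{n-1}$, and consider a grid of cubes of side $2\pi r_{k+1}$ parallel to this basis. The mean of $H(w_Q)$ over each of them is $\av H$. Those that meet $Q$ have total volume at most $(1+CM^{-2})|Q|$. Lemma \ref{lem:psi} therefore gives
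\[
\int_QE_{k+1}\,dx\le\Big(\gamma_0+\frac CM\Big)\int_QE_k\,dx\le\gamma\int_QE_k\,dx
\]
for large $M$.

Sum this over the cubes that meet a given ball, and iterate. Each step enlarges the radius by at most $CM^2r_{k+1}$, and these increments add up to less than one. Since $E_0=2+A$, we obtain $\int_{|x|\le R}E_k\,dx\le C(R+1)^{n-1}\gamma^k$. Finally, $(b_k^\tau)^q\lambda_k\le E_k$.
\end{proof}

This was the last condition on $M$, so $\rho=M^{-10}$ is now fixed.

\begin{proof}[Proof of part (ii) of Theorem \ref{thm:scales}]
Fix $\tau$ and write $b_k=b_k^\tau$. Let $\mu$ be the image of $\omega^\tau$ under $(x,f(x))\mapsto x$.

Let $S\subset\R^{n-1}$ be a cube of diameter $t=r_{k+1}$, and let $x\in S$. The functions $b_k$ and $\lambda_k$ vary by at most a factor $2$ on $S$. By Lemma \ref{lem:geometry}, the oscillation of $f$ on $S$ is at most $C\lambda_k(x)t$. So the part of $\Gamma_f$ above $S$ is covered by at most $C\lambda_k(x)$ balls of radius $t$ centered on that part. Corollary \ref{cor:ball} gives
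\begin{equation}\label{eq:cube}
\mu(S)\le Cr_1^{-1}b_k(x)\lambda_k(x)\,t^{n-1}\le Cr_1^{-1}\int_Sb_k\lambda_k\,dy .
\end{equation}

Define $\theta\in(0,1)$ by $\theta^{q-1}=\gamma^{1/2}$. For $R\ge1$, let
\[
Z_k=\{x:|x|\le R,\ b_k(x)>\theta^k\}.
\]
Take a grid of cubes of diameter $r_{k+1}$. On each cube that meets $Z_k$ we have $b_k\ge\theta^k/2$. By \eqref{eq:cube} and Lemma \ref{lem:moment},
\[
\mu(Z_k)\le Cr_1^{-1}\theta^{-k(q-1)}\int_{|y|\le R+1}b_k^q\lambda_k\,dy\le Cr_1^{-1}R^{n-1}\gamma^{k/2}.
\]
The right side is summable in $k$, and $R$ is arbitrary. By the Borel--Cantelli lemma, $\mu$-almost every $x$ satisfies $b_k(x)\le\theta^k$ for all large $k$. For such $x$ and $k$, Corollary \ref{cor:ball} is the required estimate, with $K=C/r_1$.
\end{proof}

\end{document}
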